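\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\Pe}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hdim}{HDim}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SL}{SL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[A fractal earthquake orbit closure]
{An earthquake orbit closure of Hausdorff dimension $15/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Thurston's earthquake flow on the bundle of unit length measured
laminations over the moduli space of closed hyperbolic surfaces of genus $g$.
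For every $g\ge2$ we construct an orbit whose closure has Hausdorff dimension
exactly $\tfrac{15}2$. In particular, the analog of Ratner's orbit closure
theorem is false for earthquakes. The corresponding failure for the horocycle
flow on translation surfaces is due to Chaika, Smillie and Weiss.
\end{abstract}
\maketitle

\section{Introduction}
In the 1970s, Thurston extended the operation of twisting a hyperbolic surface
$X$ along a simple closed geodesic to an arbitrary measured lamination $\lambda$
(see \cite{Ke1}). The resulting surface $E_\lambda X$ is the \emph{earthquake}
of $X$ along $\lambda$. Let $P^1\M_g$ be the space of pairs $(X,\lambda)$, where
$X$ is closed of genus $g$ and $\lambda$ has length $\ell_X(\lambda)=1$, modulo
the mapping class group. The \emph{earthquake flow} on $P^1\M_g$ is
$$(X,\lambda)\mapsto(E_{t\lambda}X,\lambda),\qquad t\in\R.$$

This flow resembles a unipotent flow on a homogeneous space. Minsky and Weiss
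\cite{MW} proved that it satisfies quantitative nondivergence. Mirzakhani
\cite{Mi} proved that it is ergodic, by constructing a measurable conjugacy with
the horocycle flow on quadratic differentials. Orbit closures of unipotent flows
are smooth submanifolds, by Ratner's theorem \cite{Ra}, and one would like to
know how much of this rigidity holds for earthquakes. See \cite{Wr} for a survey.

For the horocycle flow, Chaika, Smillie and Weiss \cite{CSW} found an orbit
closure in the stratum $\mathcal H(1,1)$ whose Hausdorff dimension lies in
$[5.5,6)$. Their theorem does not transfer to earthquakes. Calderon and Farre
\cite{CF1,CF2} extended Mirzakhani's conjugacy to a Borel bijection and found
many points of continuity, but the bijection is not continuous, and
Arana-Herrera and Wright \cite{AW} showed that there is no orbifold conjugacy
between the two flows. To our knowledge, it has remained open whether an
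earthquake orbit closure can have nonintegral dimension.

We answer this question in every genus. Dimensions are computed using the smooth
structure of Teichm\"uller space and Thurston's piecewise linear structure on
measured laminations.

\begin{theorem}\label{thm:main}
For every $g\ge2$, the earthquake flow on $P^1\M_g$ has an orbit whose closure
has Hausdorff dimension $\tfrac{15}2$.
\end{theorem}

By passing to covers, it is enough to treat genus two. There the proof has three
parts: we define a closed invariant set $F$ and find a dense orbit in it, and
then we bound its dimension from above and from below.

\subsection{Sketch of the construction}
Let $\iota$ be an involution with two fixed points of the surface $S$ of genus
two. Suppose that $X$ is $\iota$-symmetric and that the lamination $\mu$ does
not cross $\iota\mu$. Then $\lambda=\mu+\iota\mu$ is a symmetric lamination, and
the earthquake along $\mu$ commutes with the earthquake along $\lambda$ while in
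general destroying the symmetry of $X$. The set $F$, defined in \S\ref{s:F},
consists of pairs $(E_\mu X,\lambda)$ of this kind. The idea of displacing a
symmetric locus by means of a second transverse measure is that of the
\emph{tremors} of \cite{CSW}.

The dense orbit is found in \S\ref{s:dense} by an elementary argument which does
not use Mirzakhani's conjugacy. We show that any two invariant open sets meet a
common torus of Fenchel--Nielsen twists on which the flow is minimal.

\subsection{Sketch of the upper bound}
Symmetric laminations form a space of dimension $4$. If $\mu\ne\iota\mu$, then
Masur's criterion \cite{Ma} forces the Teichm\"uller rays determined by $\lambda$
to diverge. As in \cite{AC,CM,AAEKMU}, this confines $\lambda$ to a set of
codimension at least $\tfrac12$. The remaining point is to control the
difference $\mu-\iota\mu$. In train track coordinates it lies in a plane on
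which Thurston's symplectic form is an area form. Since this form is bounded by
intersection number, the line spanned by $\mu-\iota\mu$ is a \emph{Lipschitz}
function of $\lambda$. Thus $\mu$ ranges over a set of dimension at most
$\tfrac72+1$. The surface $X$ contributes $4$ dimensions and the normalization
of length removes one. This is carried out in \S\ref{s:upper}.

\subsection{Sketch of the lower bound}
In \S\ref{s:Cantor} we build a tree of products of Dehn twists. Along each
branch, the images of three disjoint curves change direction by a summable
amount, so that they converge to three distinct laminations. Summable errors of
this kind are the classical source of nonergodic foliations \cite{Ve,Kea,MS}.
The use of a tree of Dehn twists with summable errors to bound Hausdorff
dimension from below is due to Cheung \cite{Ch} and Cheung, Hubert and Masur
\cite{CHM}. Our tree has $L^{3-o(1)}$ vertices at the level where the matrices
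have norm about $L$, and distinct vertices give laminations at distance at least
$L^{-2-o(1)}$. Each branch carries a two-dimensional family of symmetric
laminations, so the total dimension is at least $\tfrac32+2$. The proof is
completed in \S\ref{s:lower}.

\subsection{Orbit closures of laminations}
Lindenstrauss and Mirzakhani \cite{LM} and Hamenst\"adt \cite{Ha} described the
orbit closures of the mapping class group in the space of measured laminations
in terms of multicurves and subsurfaces. Our estimates show that the centralizer
of an involution behaves differently.

\begin{theorem}\label{thm:ML}
The set of measured laminations $\mu$ on $S$ with $i(\mu,\iota\mu)=0$ has
Hausdorff dimension $\tfrac92$. It contains a simple closed curve $c$ such that
the closure of $\R_{>0}\Gamma c$ also has dimension $\tfrac92$, where $\Gamma$
is the centralizer of $\iota$ in the mapping class group.
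\end{theorem}

\section{Earthquakes, twists, and the set $F$}\label{s:F}
This section collects the facts about earthquakes that we need, fixes a system
of curves on $S$, and defines $F$.

\subsection{Earthquakes}
Let $\T$, $\ML$ and $\Mod$ be the Teichm\"uller space, the space of measured
laminations and the mapping class group of $S$. We give $\ML$ a metric $d$ which
is locally bi-Lipschitz to the Euclidean metric in train track coordinates. Let
$e_\mu$ be the vector field on $\T$ generating the flow $E_{t\mu}$. Throughout,
$c$ and $C$ without subscripts denote positive constants in estimates.

\begin{theorem}[\cite{Ke1,Ke2}]\label{thm:Ke}
The map $(X,\mu)\mapsto E_\mu X$ is continuous. Moreover:
\begin{enumerate}
\item[(i)] The function $\ell_\mu:X\mapsto\ell_X(\mu)$ is real analytic, and it
depends continuously on $\mu$ in the $C^\infty$ topology on compact sets.
\item[(ii)] Up to a universal factor, $e_\mu$ is the Hamiltonian vector field of
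$\ell_\mu$ for the Weil--Petersson form.
\item[(iii)] For each $X$, the map $\mu\mapsto e_\mu(X)$ is injective.
\end{enumerate}
\end{theorem}

If $i(\mu,\nu)=0$, then $\mu+\nu$ is a measured lamination, the two earthquake
flows commute and preserve both $\ell_\mu$ and $\ell_\nu$, and
$E_{\mu+\nu}=E_\mu E_\nu$.

\begin{theorem}[\cite{Re,Th,LS}]\label{thm:Lip}
The intersection number on $\ML\times\ML$ and the length pairing on
$\T\times\ML$ are locally Lipschitz.
\end{theorem}

\begin{lemma}\label{lem:Holder}
The map $(X,\mu)\mapsto E_\mu X$ is locally H\"older of every exponent less
than one.
\end{lemma}
\begin{proof}
Let $\mu,\mu'$ range over a compact set, and put $f=\ell_\mu-\ell_{\mu'}$. On a
closed ball in $\T$ we have $\|f\|_{C^0}\le Cd(\mu,\mu')$ by
Theorem~\ref{thm:Lip}, and each norm $\|f\|_{C^m}$ is bounded by
Theorem~\ref{thm:Ke}(i). By interpolation,
$$\|f\|_{C^1}\le C_m\,d(\mu,\mu')^{1-1/m}.$$
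By Theorem~\ref{thm:Ke}(ii), the same bound holds for $\|e_\mu-e_{\mu'}\|_{C^0}$,
and the fields $e_\mu$ are uniformly Lipschitz on compact sets. Trajectories of
duration one starting in a compact set remain in a compact set, so Gronwall's
inequality applies.
\end{proof}

\subsection{Six curves}\label{ss:curves}
Let $c_1,c_2,c_3,c_2',c_1'$ be the standard chain of simple closed curves on
$S$: consecutive curves meet once and the others are disjoint. Let $\sigma$ be
the separating curve bounding a neighborhood of $c_1\cup c_2$. It meets $c_3$
twice and misses the other four curves. Let $\iota$ be a rotation of order two
that reverses the chain. It preserves $c_3$ and $\sigma$, and $S/\iota$ is a
torus with two cone points. The fixed sets $\T^\iota$ and $\ML^\iota$ are the
Teichm\"uller space and the lamination space of this orbifold, and both have
dimension $4$. Let $\Gamma$ be the centralizer of $\iota$ in $\Mod$.

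We use Penner's construction \cite{Pe} for the multicurves
$$\mathcal A=\{c_1,c_3,c_1'\},\qquad \mathcal B=\{c_2,\sigma,c_2'\}.$$
Let $\Pe\cong\R_{\ge0}^6$ be the cone of weights on the six curves, and let
$|\cdot|$ be the $\ell^1$ norm on $\R^6$. Smoothing all crossings in the same
direction defines a homogeneous piecewise linear map $\Pe\to\ML$ which commutes
with $\iota$. The intersection number of the image of $x$ with one of the six
curves $\gamma$ is $\sum_\delta i(\gamma,\delta)x_\delta$. The positive twist
about $\gamma\in\mathcal A$, or the negative twist about $\gamma\in\mathcal B$,
acts on $\Pe$ by adding this number to $x_\gamma$.

The intersection matrix of $\mathcal A$ with $\mathcal B$ has determinant $2$.
So $x$ is a linear function of six intersection numbers, and $\Pe\to\ML$ is a
locally bi-Lipschitz embedding. We identify $\Pe$ with its image. Also, the
above twists preserve the nondegenerate skew form
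$$\sum_{\gamma\in\mathcal A,\,\delta\in\mathcal B}
i(\gamma,\delta)(x_\gamma y_\delta-x_\delta y_\gamma).$$
Hence every product $M$ of them satisfies
\begin{equation}\label{eq:inverse}
\|M^{-1}\|\le C\|M\|.
\end{equation}

Let $T_1,T_2,T_3,T_4\in\Gamma$ be the twists, with these signs, about
$c_1\cup c_1'$, $c_2\cup c_2'$, $c_3$ and $\sigma$. Their nontrivial effects on
the basis of $\Pe$ are the following, together with the images of these rules
under $\iota$:
\begin{equation}\label{eq:twists}
\begin{aligned}
T_1&:\ c_2\mapsto c_2+c_1,\\
T_2&:\ c_1\mapsto c_1+c_2,\qquad c_3\mapsto c_3+c_2+c_2',\\
T_3&:\ c_2\mapsto c_2+c_3,\qquad \sigma\mapsto\sigma+2c_3,\\
T_4&:\ c_3\mapsto c_3+2\sigma.
\end{aligned}
\end{equation}
On the span of $c_1,c_2$, the twists $T_1,T_2$ act by the two elementary
matrices. Every matrix in $\SL_2(\Z)$ with nonnegative entries is thus given by
a positive word in $T_1,T_2$. We use the same letter for the matrix and the word.

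\begin{definition}
Let $Z=\{\mu\in\ML:i(\mu,\iota\mu)=0\}$, and let $Z_0$ be the closure of
$\R_{>0}\Gamma c_1$.
\end{definition}

Both sets are closed $\Gamma$-invariant cones, and $Z_0\subset Z$.

\begin{lemma}\label{lem:cone}
For all $x,y,z\ge0$ we have $xc_1+yc_1'+z\sigma\in Z_0$.
\end{lemma}
\begin{proof}
For coprime $p,q>0$ and $l\ge0$, the curve $\gamma=T_2^lT_3(pc_1+qc_2)$ belongs
to $\Gamma c_1$. Its weights on $c_2,c_2',c_3$ are $q+l(p+q)$, $lq$ and $q$. For
positive integers $u,v$ we get
$$\lim_{m\to\infty}\frac1mT_1^{mu}T_4^{mv}\gamma
=u\bigl(q+l(p+q)\bigr)c_1+ulq\,c_1'+2vq\,\sigma.$$
The rays through these limits are dense among those with $x\ge y$. Apply
$\iota\in\Gamma$ to obtain the rest.
\end{proof}

\subsection{The set $F$}
Let
$$W=\{(X,\mu)\in\T^\iota\times Z_0:\ell_X(\mu)=\tfrac12\}.$$
We write $(X,[\mu])$ for the point of $W$ obtained by rescaling a nonzero $\mu$.
Define
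$$\phi_t(X,\mu)=(E_{t(\mu+\iota\mu)}X,\mu),\qquad
\Phi(X,\mu)=(E_\mu X,\mu+\iota\mu).$$
Then $\phi_t$ is a flow on $W$ commuting with $\Gamma$. The lamination
$\mu+\iota\mu$ has length one on $X$, hence also on $E_\mu X$. The map $\Phi$ is
continuous and $\Gamma$-equivariant, and it carries $\phi_t$ to the earthquake
flow.

\begin{definition}
Let $F$ be the image of $\Phi(W)$ in $P^1\M_2$.
\end{definition}

\begin{lemma}\label{lem:closed}
The set $F$ is closed and invariant under the earthquake flow.
\end{lemma}
\begin{proof}
Only closedness needs proof. Suppose that $h_n\Phi(X_n,\mu_n)$ converges, where
$h_n\in\Mod$. The laminations $h_n\mu_n$ have length $\frac12$ on the convergent
sequence of surfaces $h_nE_{\mu_n}X_n$, so we may assume that they converge.
Undoing the earthquakes, we see that $h_nX_n$ converges as well. The element
$h_n\iota h_n^{-1}$ fixes $h_nX_n$, so by proper discontinuity it is constant
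along a subsequence. After reindexing, $h_1^{-1}h_n\in\Gamma$ for all $n$. The
points $h_1^{-1}h_n(X_n,\mu_n)$ then converge in $W$, and the limit of the
original sequence lies in $h_1\Phi(W)$.
\end{proof}

\section{Twist tori, dense orbits}\label{s:dense}
Here we show that $F$ is an orbit closure. Call a subset of $W$
\emph{invariant} if it is preserved by $\Gamma$ and by the flow $\phi_t$.

We use Fenchel--Nielsen coordinates for the pants decomposition
$\{c_1,c_1',\sigma\}$. On $\T^\iota$ these reduce to the two lengths
$\ell(c_1)$, $\ell(\sigma)$ and the two twists along $c_1+c_1'$ and $\sigma$.

\begin{lemma}\label{lem:IVT}
Let $B\subset\T$ be connected, and suppose that $\gamma_n/n\to\gamma$ in $\ML$,
where $\ell_\gamma$ is not constant on $B$. Then every sufficiently large real
number equals $\ell_X(\gamma_n)$ for some $X\in B$ and some $n$.
\end{lemma}
\begin{proof}
Choose $X',X''\in B$ and $s,s'$ with
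$\ell_{X'}(\gamma)<s<s'<\ell_{X''}(\gamma)$. For large $n$, the values of
$\ell_{\gamma_n}$ on $B$ include $[ns,ns']$. These intervals cover a half-line.
\end{proof}

\begin{lemma}\label{lem:lengths}
Let $O\subset W$ be nonempty, open and invariant. For every sufficiently large
$L$, and every $L'$ sufficiently large depending on $L$, there is a point
$(X,[c_1])\in O$ with
$$\ell_X(c_1)=L,\qquad\ell_X(\sigma)=L'.$$
\end{lemma}
\begin{proof}
By the definition of $Z_0$ and invariance, $O$ contains a point $(X_0,[c_1])$.
Let $\gamma_n=T_1^nT_2c_1=(n+1)c_1+c_2$. There is a ball $B\subset\T^\iota$
about $X_0$ such that $B\times\{[\gamma_n]\}\subset O$ for all large $n$. By
Lemma~\ref{lem:IVT}, every large $L$ equals $\ell_X(\gamma_n)$ for such an $n$
and some $X\in B$. Applying $(T_1^nT_2)^{-1}$, we obtain $(X_1,[c_1])\in O$ with
$\ell_{X_1}(c_1)=L$.

Let $B'$ be a connected neighborhood of $X_1$ in the level set
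$\{\ell(c_1)=L\}\subset\T^\iota$ with $B'\times\{[c_1]\}\subset O$. The length
of $\sigma$ is not constant on $B'$. Let
$\sigma_n=T_4^nT_3\sigma=(4n+1)\sigma+2c_3$. By Lemma~\ref{lem:IVT}, every large
$L'$ equals $\ell_X(\sigma_n)$ for some $n$ and some $X\in B'$. Since $T_4^nT_3$
fixes $c_1$, applying its inverse gives the required point.
\end{proof}

\begin{proposition}\label{prop:dense}
The set $F$ is the closure of an earthquake orbit.
\end{proposition}
\begin{proof}
We claim that any two nonempty open invariant sets $O,O'\subset W$ meet. By
Lemma~\ref{lem:lengths} they contain points $(X,[c_1])$ and $(X',[c_1])$ with
the same lengths $L,L'$. Thus $X'$ is obtained from $X$ by twisting along
$c_1+c_1'$ and $\sigma$.

By Lemma~\ref{lem:cone}, $\mu=c_1+\eps\sigma$ lies in $Z_0$. Choose $\eps>0$ so
small that $(X,[\mu])\in O$ and $(X',[\mu])\in O'$, and such that $\eps L/L'$ is
irrational. The twists $T_1,T_4$ fix $\mu$, and the quotient of the plane of
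twists of $X$ by the group they generate is the torus $\R^2/(L\Z\times L'\Z)$.
On this torus $\phi_t$ is a linear flow in the direction $(1,2\eps)$, so it is
minimal. Hence the orbit of $(X,[\mu])$ meets $O'$, proving the claim.

The claim shows that the invariant set generated by any nonempty open set is
dense in $W$. Since $W$ is locally compact and second countable, Baire's theorem
gives a point whose orbit under $\Gamma$ and $\phi_t$ is dense in $W$. The
earthquake orbit of its image is dense in $F$, which is closed by
Lemma~\ref{lem:closed}.
\end{proof}

\section{Hausdorff dimension at most $15/2$}\label{s:upper}
We first bound the dimension of
$$N=\{\mu+\iota\mu:\mu\in Z,\ \mu\ne\iota\mu\}\subset\ML^\iota,$$
and then that of $Z$.

\subsection{Divergent rays}
If $\lambda,\nu\in\ML$ together fill $S$, there is a unique quadratic
differential $q(\lambda,\nu)$ with vertical foliation $\lambda$ and horizontal
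foliation $\nu$, and it depends continuously on the pair \cite{GM}. The
Teichm\"uller flow is $g_tq(\lambda,\nu)=q(e^t\lambda,e^{-t}\nu)$. The flat
length of a simple closed curve $\alpha$ on $q(\lambda,\nu)$ lies between the
maximum and the sum of $i(\alpha,\lambda)$ and $i(\alpha,\nu)$.

\begin{theorem}[\cite{Ma}]\label{thm:Masur}
If the vertical foliation of $q$ is minimal and not uniquely ergodic, then the
Riemann surface underlying $g_tq$ leaves every compact subset of moduli space
as $t\to\infty$.
\end{theorem}

The next estimate comes from the integral inequalities of Eskin and Masur
\cite{EM}. Here $r_\theta$ denotes rotation.

\begin{theorem}[{\cite[\S2]{At}, \cite[\S3]{AAEKMU}}]\label{thm:rec}
Let $\mathcal H$ be a stratum of unit area translation surfaces, and let
$\delta>0$. There is a compact set $\mathcal K\subset\mathcal H$ such that, for
$T\ge T_0\ge0$,
$$\operatorname{Leb}\{\theta: g_tr_\theta\omega\notin\mathcal K
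\text{ for all }t\in[T_0,T]\}\le Ce^{-(1-\delta)T}.$$
The constant $C$ depends on $\delta$ and $T_0$, and is uniform for $\omega$ in a
compact set.
\end{theorem}

\begin{lemma}\label{lem:N}
$\Hdim N\le\frac72$.
\end{lemma}
\begin{proof}
Fix a nonzero $\lambda_0\in\ML^\iota$. A generic $\nu_0\in\ML^\iota$ is a
maximal lamination which fills $S$ together with $\lambda_0$. Indeed, a generic
foliation of $S/\iota$ is minimal, with one-pronged singularities at the cone
points and two three-pronged singularities. So $q(\lambda_0,\nu_0)$ has simple
zeros. Choose compact polyhedral neighborhoods $K,K'\subset\ML^\iota$ of
$\lambda_0,\nu_0$ such that $q(\lambda,\nu)$ is defined and has simple zeros on
$K\times K'$. It suffices to bound $\Hdim(N\cap K)$.

Let $\|\alpha\|$ be the length of $\alpha$ on a fixed hyperbolic surface. It is
comparable to $i(\alpha,\lambda)+i(\alpha,\nu)$, uniformly on $K\times K'$. Let
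$D(\eps,T_0,T)$ be the set of $\lambda\in K$ such that for every $t\in[T_0,T]$
some simple closed curve $\alpha$ satisfies
\begin{equation}\label{eq:thin}
e^ti(\alpha,\lambda)+e^{-t}\|\alpha\|\le\eps.
\end{equation}
If $\lambda\in N$, then either $i(\alpha,\lambda)=0$ for some curve $\alpha$, or
$\lambda$ is minimal and carries the nonproportional measures $\mu,\iota\mu$. In
both cases the flat systole of $g_tq(\lambda,\nu_0)$ tends to zero, in the
second by Theorem~\ref{thm:Masur}. So for every $\eps>0$,
\begin{equation}\label{eq:cover}
N\cap K\subset\bigcup_{T_0=1}^\infty\ \bigcap_{T\ge T_0}D(\eps,T_0,T).
\end{equation}

By Theorem~\ref{thm:Lip} and homogeneity,
$|i(\alpha,\lambda)-i(\alpha,\lambda')|\le C\|\alpha\|d(\lambda,\lambda')$ on
$K$. In (\ref{eq:thin}) we have $\|\alpha\|\le\eps e^t$. Therefore the
$e^{-2T}$-neighborhood of $D(\eps,T_0,T)$ in $K$ is contained in
$D(C\eps,T_0,T)$.

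Given $\delta>0$, apply Theorem~\ref{thm:rec} to $\mathcal H(2,2,2,2)$, which
contains the orientation double covers of our differentials, rescaled to unit
area. Fix $\eps$ so small that the cover of $g_tq(\lambda,\nu)$ lies outside
$\mathcal K$ whenever $\lambda\in D(C\eps,T_0,T)$, $\nu\in K'$ and
$t\in[T_0,T]$. The product of the Thurston measures on
$\ML^\iota\times\ML^\iota$ is the Masur--Veech measure on symmetric quadratic
differentials, so it is invariant under rotation. Integrating
Theorem~\ref{thm:rec} over the rotations of $q(K\times K')$, we find that
$D(C\eps,T_0,T)$ has Thurston measure $O(e^{-(1-\delta)T})$.

A ball of radius $e^{-2T}$ in $K$ has measure at least $ce^{-8T}$. Hence
$D(\eps,T_0,T)$ is covered by $O(e^{(7+\delta)T})$ balls of radius $2e^{-2T}$.
By (\ref{eq:cover}), $\Hdim(N\cap K)\le(7+\delta)/2$.
\end{proof}

\subsection{The antisymmetric part}
For a train track $\tau$, let $V(\tau)$ be the space of real weights satisfying
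the switch conditions, and let $\Omega$ be Thurston's skew form on it
\cite[\S3.2]{PH}. If $\tau$ is $\iota$-invariant, let $V^\pm(\tau)$ be the
$\pm1$ eigenspaces of $\iota$.

\begin{lemma}\label{lem:tracks}
Every nonzero $\lambda\in\ML^\iota$ is carried by an $\iota$-invariant track
$\tau$ such that $V^-(\tau)$ is a plane on which $\Omega$ is nondegenerate, and
\begin{equation}\label{eq:Omega}
|\Omega(\mu,\nu)|\le C\,i(\mu,\nu)
\end{equation}
for all $\mu,\nu$ carried by $\tau$.
\end{lemma}
\begin{proof}
Extend the support of $\lambda$ to a geodesic lamination $\hat\lambda$ which is
maximal among $\iota$-invariant ones. No complementary region contains a fixed
point of $\iota$. Otherwise we could add the lift of a simple ray in $S/\iota$
which starts at the cone point and exits a spike or spirals to the boundary of
the region. Any other region that is not an ideal triangle would also admit a
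further leaf in the quotient. So $\hat\lambda$ is maximal.

Let $\tau$ be an invariant track that carries $\hat\lambda$ snugly. By
\cite{Bo}, $V(\tau)$ has dimension $6$, the form $\Omega$ is nondegenerate, and
shear coordinates embed $\T$ as an open subset of $V(\tau)$. The embedding
commutes with $\iota$, so $\dim V^+(\tau)=\dim\T^\iota=4$. Since $\iota$
preserves $\Omega$, its two eigenspaces are orthogonal. This gives the assertion
about $V^-(\tau)$.

Up to a constant factor, $\Omega$ is the algebraic intersection number on the
orientation cover of a tie neighborhood of $\tau$. Two multicurves carried by
$\tau$ can be put in minimal position inside this neighborhood, transversely to
the ties. This gives (\ref{eq:Omega}) for multicurves, and the general case
follows by homogeneity and continuity.
\end{proof}

\begin{proposition}\label{prop:Z}
$\Hdim Z\le\frac92$.
\end{proposition}
\begin{proof}
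For $\mu\in Z$ put $\lambda=\mu+\iota\mu$. There are countably many tracks up to
isotopy, so we may restrict to those $\mu$ for which $\lambda$ is carried by a
fixed $\tau$ as in Lemma~\ref{lem:tracks}. Then $\mu$ is also carried by $\tau$,
and
$$\mu=\tfrac12(\lambda+\beta),\qquad\beta=\mu-\iota\mu\in V^-(\tau).$$
The set where $\beta=0$ has dimension at most $4$. The rest is a countable union
of sets $Y$ on which $\lambda$ and $\beta$ are bounded, $\beta$ is bounded away
from zero, and $\beta$ lies in a fixed sector of angle $\pi/2$.

For $\mu,\mu'\in Y$, expand $\Omega(\beta,\beta')$ into four terms. The
corresponding four intersection numbers add up to $i(\lambda,\lambda')$. Since
$i(\lambda,\lambda)=0$, inequality (\ref{eq:Omega}) and Theorem~\ref{thm:Lip}
give
$$|\Omega(\beta,\beta')|\le C\,i(\lambda,\lambda')\le C\,d(\lambda,\lambda').$$
As $\Omega$ is an area form on $V^-(\tau)$, the unit vector in the direction of
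$\beta$ is a Lipschitz function of $\lambda$ on $Y$. So $Y$ is a Lipschitz image
of a subset of $N\times\R$, and $\Hdim Y\le\frac72+1$ by Lemma~\ref{lem:N}.
\end{proof}

\begin{corollary}\label{cor:upper}
$\Hdim F\le\frac{15}2$.
\end{corollary}
\begin{proof}
The projectivization of the cone $Z_0$ has dimension at most $\frac72$. The set
$W$ is a locally Lipschitz image of its product with $\T^\iota$, so
$\Hdim W\le4+\frac72$. On each of the tracks above, $\mu\mapsto\mu+\iota\mu$ is
linear. By Lemma~\ref{lem:Holder}, $\Phi$ does not increase dimension.
\end{proof}

\section{Cantor set construction}\label{s:Cantor}
The aim of this section is to produce a set of dimension at least $\frac72$ of
symmetric laminations, each of which splits unevenly within $Z_0$. All
computations take place in the cone $\Pe$ of \S\ref{ss:curves}.

\subsection{Choice of parameters}
For $j\ge1$ put
$$R_j=2^{j^2},\qquad k_j=1000^j,\qquad \Lambda_j=\sum_{i\le j}\log R_i.$$
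Note that $\Lambda_j$ has order $j^3$.

There are at least $cR_j^2$ coprime pairs $(p,q)$ with
$$R_j\le q\le2R_j,\qquad k_j\le p/q\le k_j+1.$$
Complete each pair to a matrix
$$A=\begin{pmatrix}p&p'\\q&q'\end{pmatrix}\in\SL_2(\Z),\qquad q\le q'<2q,$$
so that $0\le p'\le2p$. The interval $I(A)=[p'/q',p/q]$ has length at most
$R_j^{-2}$, and distinct fractions $p/q$ are at least $\frac14R_j^{-2}$ apart.
We keep every fifth fraction, so that the retained intervals are pairwise
disjoint. Let $\mathcal G_j\subset\Gamma$ consist of the words
$$G=A\,T_4^n\,T_3,\qquad 100p\le n<100p+R_j,$$
where $A$ is a retained matrix. Then
\begin{equation}\label{eq:count}
\#\mathcal G_j\ge cR_j^3.
\end{equation}

Write a vector of the symmetric cone $\Pe^\iota$ as
$$x=x_1(c_1+c_1')+x_2(c_2+c_2')+x_3c_3+x_4\sigma,$$
and put $u(x)=(x_1+x_3,x_2)$. By (\ref{eq:twists}), the word $A$ fixes $x_3$ and
$x_4$ and acts on the column vector $u(x)$ by the matrix $A$. Consequently
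\begin{equation}\label{eq:G}
\begin{aligned}
Gc_1&=pc_1+qc_2,\\
Gc_3&=c_3+(p-1)(c_1+c_1')+q(c_2+c_2')+2n\sigma,\\
Gc_2&=p'c_1+q'c_2+Gc_3,\\
G\sigma&=\sigma+2Gc_3.
\end{aligned}
\end{equation}

\subsection{Limits along a branch}
A \emph{branch} is a sequence $w=(G_j)\in\prod_j\mathcal G_j$. Given a branch,
let $M_j=G_1\cdots G_j$.

\begin{lemma}\label{lem:limits}
The limits
$$\xi_w=\lim_j\frac{M_jc_1}{|M_jc_1|},\qquad
\eta_w=\lim_j\frac{M_j\sigma}{|M_j\sigma|}$$
exist uniformly in $w$, and satisfy $|\xi_w-c_1|<\frac1{20}$ and
$|\eta_w-\sigma|<\frac1{20}$. Moreover,
\begin{equation}\label{eq:norm}
\log\|M_j\|\le\Lambda_j+O(j^2).
\end{equation}
\end{lemma}
\begin{proof}
Let $a_j,b_j,m_j,s_j$ be the images of $c_1,c_2,c_3,\sigma$ under $M_j$, and let
$\rho_j=|s_j|/|a_j|$. We show by induction that
\begin{equation}\label{eq:induct}
|b_j|,|m_j|\le|s_j|,\qquad 200^j\le\rho_j\le420^j.
\end{equation}
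This holds for $j=0$. Assume it for $j-1$, and omit that subscript. Put
$\eps_j=420^{j-1}/1000^j$. Since $p\ge k_jq$,
\begin{equation}\label{eq:small}
q|s|=q\rho|a|\le\eps_j\,p|a|.
\end{equation}
By (\ref{eq:G}),
\begin{align*}
a_j&=pa+qb, & m_j&=2ns+e,\\
b_j&=p'a+q'b+m_j, & s_j&=s+2m_j=(4n+1)s+2e,
\end{align*}
where $e=m+(p-1)(a+\iota a)+q(b+\iota b)$. From (\ref{eq:small}) we get
$$|e|\le3p|a|,\qquad|p'a+q'b|\le3p|a|\le|m_j|.$$
All these vectors are nonnegative, so their norms add. Thus
$|b_j|\le2|m_j|\le|s_j|$. As $100p\le n\le101p$, we also have
$$p|a|\le|a_j|\le2p|a|,\qquad400p|s|\le|s_j|\le420p|s|.$$
This proves (\ref{eq:induct}). It also proves (\ref{eq:norm}), since $s_j$ is
the largest column of $M_j$ and $\log p=\log R_j+O(j)$.

Adding $v'$ to $v$ moves the normalized vector by at most $2|v'|/|v|$. At step
$j$, the direction of $a$ therefore moves by at most $2\eps_j$, and the
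direction of $s$ by at most
$$\frac{12p|a|}{400p|s|}\le\frac3{100}\,200^{1-j}.$$
Each of these two series has sum less than $\frac1{20}$.
\end{proof}

\begin{lemma}\label{lem:split}
The laminations $\xi_w,\iota\xi_w,\eta_w$ are distinct and pairwise have
intersection number zero. Every nonnegative combination of them lies in $Z_0$.
\end{lemma}
\begin{proof}
They are distinct by Lemma~\ref{lem:limits}, and they are limits of multiples of
the disjoint curves $M_jc_1,M_jc_1',M_j\sigma$. Nonnegative combinations of
these curves lie in $Z_0$, by Lemma~\ref{lem:cone} and $\Gamma$-invariance. For
these curves, addition in $\Pe$ agrees with addition of laminations. All of this
passes to the limit.
\end{proof}

\subsection{Gaps between branches}
For a branch $w$ and $x,y\in[1,2]$, put
$$\lambda(w,x,y)=x(\xi_w+\iota\xi_w)+y\eta_w.$$
Let $N_0$ be the set of all these laminations. Note that
$\lambda(w,x,y)\in M_j\Pe^\iota$ for every $j$, because these cones are closed
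and nested.

\begin{lemma}\label{lem:decode}
A nonzero vector of $G_jG_{j+1}\Pe^\iota$ determines the element
$G_j\in\mathcal G_j$.
\end{lemma}
\begin{proof}
Write the vector as $x=Ay$, where $y=T_4^nT_3z$ and $z\in G_{j+1}\Pe^\iota$. By
(\ref{eq:G}), $z$ is not a multiple of $c_1+c_1'$. Hence
$$x_3=y_3=z_3+2z_2+2z_4>0,\qquad x_4=y_4=z_4+2ny_3.$$
So $2n\le x_4/x_3\le2n+\frac12$, which determines $n$. Also $u(x)=Au(y)$, where
$u(y)$ is nonnegative and nonzero. The ratio of the two entries of $u(x)$
therefore lies in $I(A)$, which determines $A$.
\end{proof}

\begin{lemma}\label{lem:gaps}
There is a constant $C_0$ such that, if the branches $w,\tilde w$ differ among
their first $j$ terms, then
$$|\lambda(w,x,y)-\lambda(\tilde w,\tilde x,\tilde y)|
\ge r_j:=\exp(-2\Lambda_j-C_0j^2).$$
\end{lemma}
\begin{proof}
Since $r_j$ decreases, we may assume that the first difference is in the $j$th
term. Call the two laminations $\lambda,\tilde\lambda$, and let $M=M_{j-1}$.
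Then $M^{-1}\lambda\in G_jG_{j+1}\Pe^\iota$ and
$M^{-1}\tilde\lambda\in\tilde G_j\tilde G_{j+1}\Pe^\iota$. By
Lemma~\ref{lem:decode}, these cones meet the simplex $\{|v|=1\}$ in disjoint
polytopes. Their vertices are rational points of height $e^{O(j^2)}$. The
squared Euclidean distance between the polytopes is therefore a nonzero rational
number of height $e^{O(j^2)}$. It follows that
$$|M^{-1}(\lambda-\tilde\lambda)|\ge e^{-O(j^2)}|M^{-1}\lambda|
\ge e^{-O(j^2)}\|M\|^{-1}.$$
Divide by $\|M^{-1}\|$ and use (\ref{eq:inverse}) and (\ref{eq:norm}).
\end{proof}

\begin{proposition}\label{prop:N0}
$\Hdim N_0\ge\frac72$.
\end{proposition}
\begin{proof}
Choose the $G_j$ independently and uniformly, and choose $(x,y)$ uniformly in
$[1,2]^2$. Let $\nu$ be the law of $\lambda(w,x,y)$. Let $U$ be a set of
diameter $r$, where $r_{j+1}\le r<r_j$. By Lemma~\ref{lem:gaps}, all branches
contributing to $U$ have the same first $j$ terms. For each branch, the map
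$(x,y)\mapsto\lambda(w,x,y)$ is uniformly bi-Lipschitz, by
Lemma~\ref{lem:limits}. So (\ref{eq:count}) gives
$$\nu(U)\le\frac{Cr^2}{\#\mathcal G_1\cdots\#\mathcal G_j}
\le r^2\exp(-3\Lambda_j+O(j)).$$
Since $\log(1/r)\le\log(1/r_{j+1})=(2+o(1))\Lambda_j$, we obtain
$\nu(U)\le r^{7/2-o(1)}$. The mass distribution principle gives the result.
\end{proof}

\section{Hausdorff dimension $15/2$}\label{s:lower}
It remains to add the dimensions of the fibers over $N_0$. We use the following
consequence of Eilenberg's inequality \cite[2.10.25]{Fe}.

\begin{lemma}\label{lem:fibers}
Let $\pi:Y\to Y'$ be a locally Lipschitz map between subsets of Euclidean
spaces. If every fiber of $\pi$ has positive $m$-dimensional Hausdorff measure,
then $\Hdim Y\ge\Hdim Y'+m$.
\end{lemma}

For $\lambda=\lambda(w,x,y)\in N_0$ and $|t|\le\frac12$, put
$$\mu_t=x(\tfrac12+t)\xi_w+x(\tfrac12-t)\iota\xi_w+\tfrac y2\eta_w.$$
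Then $\mu_t\in Z_0$ by Lemma~\ref{lem:split}, and $\mu_t+\iota\mu_t=\lambda$.

\begin{lemma}\label{lem:lower}
$\Hdim F\ge\frac{15}2$.
\end{lemma}
\begin{proof}
Consider the projection from $\Phi(W)$ to projective classes of laminations. For
$\lambda\in N_0$, the fiber over $[\lambda]$ contains the surfaces
$$Y(X,t)=E_{\mu_t/\ell_X(\lambda)}X,\qquad X\in\T^\iota,\quad|t|<\tfrac12.$$
The map $Y$ is smooth, since it is obtained from three commuting smooth flows
with times depending smoothly on $(X,t)$. The map $Y(\cdot,0)$ is the time
$\frac12$ map of the vector field $e_\lambda/\ell_\lambda$, so it is a
diffeomorphism of $\T^\iota$. Moreover,
$$\frac{\partial Y}{\partial t}(X,0)
=\frac{x}{\ell_X(\lambda)}\bigl(e_{\xi_w}-e_{\iota\xi_w}\bigr)(Y(X,0)).$$
This vector is nonzero by Theorem~\ref{thm:Ke}(iii). It is negated by $\iota$,
so it is not tangent to $\T^\iota$. Thus $Y$ is an immersion near $t=0$, and the
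fiber has positive $5$-dimensional measure.

The projectivization of $N_0$ has dimension at least $\frac52$, by
Proposition~\ref{prop:N0}. Lemma~\ref{lem:fibers} now gives
$\Hdim\Phi(W)\ge\frac52+5$. Passing to the quotient by $\Mod$ does not change
dimension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $g=2$, combine Proposition~\ref{prop:dense}, Corollary~\ref{cor:upper} and
Lemma~\ref{lem:lower}.

For $g>2$, choose an unbranched cover $\pi:S_g\to S$ of degree $g-1$. The
mapping classes that lift form a subgroup of finite index in $\Mod$. Let
$P\to P^1\M_2$ be the corresponding finite cover. The formula
$$(X,\lambda)\mapsto\Bigl(\pi^*X,\frac{\pi^*\lambda}{g-1}\Bigr)$$
defines a map $P\to P^1\M_g$, which is proper by Mumford's compactness criterion
and sends earthquake orbits onto earthquake orbits. It preserves Hausdorff
dimension, because $\pi^*$ is a smooth embedding on Teichm\"uller space and a
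piecewise linear embedding on laminations.

Lift a dense orbit of $F$ to $P$. The closure of the lift projects onto $F$, so
it has dimension $\frac{15}2$. Its image in $P^1\M_g$ is an orbit closure of the
same dimension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ML}]
The map $\mu\mapsto\mu+\iota\mu$ is linear on $\Pe$. Over each point of $N_0$,
its fiber in $Z_0\cap\Pe$ contains the nontrivial segment $\{\mu_t\}$. By
Lemma~\ref{lem:fibers} and Proposition~\ref{prop:N0}, $\Hdim Z_0\ge\frac92$.
Since $Z_0\subset Z$, Proposition~\ref{prop:Z} shows that both sets have
dimension $\frac92$.
\end{proof}

\begin{thebibliography}{AAEKMU}

\bibitem[AAEKMU]{AAEKMU} H. Al-Saqban, P. Apisa, A. Erchenko, O. Khalil,
S. Mirzadeh and C. Uyanik, \emph{Exceptional directions for the Teichm\"uller
geodesic flow and Hausdorff dimension}, J. Eur. Math. Soc. 23 (2021).

\bibitem[AW]{AW} F. Arana-Herrera and A. Wright, \emph{The asymmetry of
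Thurston's earthquake flow}, Geom. Topol. 28 (2024).

\bibitem[At]{At} J. Athreya, \emph{Quantitative recurrence and large deviations
for Teichm\"uller geodesic flow}, Geom. Dedicata 119 (2006).

\bibitem[AC]{AC} J. Athreya and J. Chaika, \emph{The Hausdorff dimension of
non-uniquely ergodic directions in $H(2)$ is almost everywhere $1/2$},
Geom. Topol. 19 (2015).

\bibitem[Bo]{Bo} F. Bonahon, \emph{Shearing hyperbolic surfaces, bending pleated
surfaces and Thurston's symplectic form}, Ann. Fac. Sci. Toulouse Math. 5 (1996).

\bibitem[CF1]{CF1} A. Calderon and J. Farre, \emph{Shear-shape cocycles for
measured laminations and ergodic theory of the earthquake flow},
Geom. Topol. 28 (2024).

\bibitem[CF2]{CF2} A. Calderon and J. Farre, \emph{Continuity of the
orthogeodesic foliation and ergodic theory of the earthquake flow},
preprint (2024).

\bibitem[CM]{CM} J. Chaika and H. Masur, \emph{The set of non-uniquely ergodic
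$d$-IETs has Hausdorff codimension $1/2$}, Invent. Math. 222 (2020).

\bibitem[CSW]{CSW} J. Chaika, J. Smillie and B. Weiss, \emph{Tremors and
horocycle dynamics on the moduli space of translation surfaces},
arXiv:2004.04027.

\bibitem[Ch]{Ch} Y. Cheung, \emph{Hausdorff dimension of the set of nonergodic
directions}, Ann. of Math. 158 (2003).

\bibitem[CHM]{CHM} Y. Cheung, P. Hubert and H. Masur, \emph{Dichotomy for the
Hausdorff dimension of the set of nonergodic directions},
Invent. Math. 183 (2011).

\bibitem[EM]{EM} A. Eskin and H. Masur, \emph{Asymptotic formulas on flat
surfaces}, Ergodic Theory Dynam. Systems 21 (2001).

\bibitem[Fe]{Fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem[GM]{GM} F. Gardiner and H. Masur, \emph{Extremal length geometry of
Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).

\bibitem[Ha]{Ha} U. Hamenst\"adt, \emph{Invariant Radon measures on measured
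lamination space}, Invent. Math. 176 (2009).

\bibitem[Kea]{Kea} M. Keane, \emph{Non-ergodic interval exchange
transformations}, Israel J. Math. 26 (1977).

\bibitem[Ke1]{Ke1} S. Kerckhoff, \emph{The Nielsen realization problem},
Ann. of Math. 117 (1983).

\bibitem[Ke2]{Ke2} S. Kerckhoff, \emph{Earthquakes are analytic},
Comment. Math. Helv. 60 (1985).

\bibitem[LM]{LM} E. Lindenstrauss and M. Mirzakhani, \emph{Ergodic theory of the
space of measured laminations}, Int. Math. Res. Not. (2008).

\bibitem[LS]{LS} F. Luo and R. Stong, \emph{Cauchy inequality and the space of
measured laminations, I and II}, preprints (2000).

\bibitem[Ma]{Ma} H. Masur, \emph{Hausdorff dimension of the set of nonergodic
foliations of a quadratic differential}, Duke Math. J. 66 (1992).

\bibitem[MS]{MS} H. Masur and J. Smillie, \emph{Hausdorff dimension of sets of
nonergodic measured foliations}, Ann. of Math. 134 (1991).

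\bibitem[MW]{MW} Y. Minsky and B. Weiss, \emph{Nondivergence of horocyclic flows
on moduli space}, J. Reine Angew. Math. 552 (2002).

\bibitem[Mi]{Mi} M. Mirzakhani, \emph{Ergodic theory of the earthquake flow},
Int. Math. Res. Not. (2008).

\bibitem[Pe]{Pe} R. Penner, \emph{A construction of pseudo-Anosov
homeomorphisms}, Trans. Amer. Math. Soc. 310 (1988).

\bibitem[PH]{PH} R. Penner and J. Harer, \emph{Combinatorics of Train Tracks},
Princeton University Press, 1992.

\bibitem[Ra]{Ra} M. Ratner, \emph{Raghunathan's topological conjecture and
distributions of unipotent flows}, Duke Math. J. 63 (1991).

\bibitem[Re]{Re} M. Rees, \emph{An alternative approach to the ergodic theory of
measured foliations on surfaces}, Ergodic Theory Dynam. Systems 1 (1981).

\bibitem[Th]{Th} W. Thurston, \emph{Minimal stretch maps between hyperbolic
surfaces}, arXiv:math/9801039.

\bibitem[Ve]{Ve} W. Veech, \emph{Strict ergodicity in zero dimensional dynamical
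systems and the Kronecker--Weyl theorem mod $2$},
Trans. Amer. Math. Soc. 140 (1969).

\bibitem[Wr]{Wr} A. Wright, \emph{Mirzakhani's work on earthquake flow},
in Teichm\"uller Theory and Dynamics, Panor. Synth\`eses 58 (2022).

\end{thebibliography}
\end{document}
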